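\documentclass[10pt]{article}
\usepackage[total={6.8in, 9in}]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{parskip}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\op}{\mathrm{op}}

\title{Square-root scaling of the extinction time for the critical contact process on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

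\begin{document}
\maketitle

\begin{abstract}
We consider the contact process on a random $d$-regular graph with $n$ vertices, for any $d\geq 3$. Its extinction time is known to be logarithmic in $n$ when the infection rate is below the global survival threshold $\lambda_1$ of the $d$-regular tree, and exponential when it is above. We settle the critical case. For infection rates $\lambda_1+\theta/\sqrt n$, the number of infected vertices converges to a logistic Feller diffusion started from infinity, once size and time are both divided by $\sqrt n$. The extinction time divided by $\sqrt n$ converges in law, with all its moments. The same holds on any sequence of regular expanders with few short cycles. Along the way, we prove a Kolmogorov estimate and a Yaglom law for the critical contact process on every regular tree. The proofs adapt to an interacting system the reproductive value and the reproductive variance of spatial branching processes.
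\end{abstract}

\section{Introduction}

The contact process, or SIS epidemic, is the basic model for an infection that confers no immunity. On a finite graph the infection always disappears, and the phase transition is read from the time that this takes. For random regular graphs, Lalley and Su~\cite{LS} and Mourrat and Valesin~\cite{MV} located the transition at the survival threshold $\lambda_1$ of the infinite tree: the extinction time is of order $\log n$ below $\lambda_1$ and exponential in $n$ above it. These results do not cover $\lambda_1$ itself, where, to our knowledge, even the order of magnitude of the extinction time has not been determined.

The critical case is delicate for two reasons. Infected vertices form clumps and compete with their close relatives at all times, so the process is not a small perturbation of a branching random walk. Moreover, $\lambda_1$ is not explicit, and yet the growth rate of the infection has to be known to within $o(n^{-1/2})$.

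In this work, we determine the scaling limit throughout the critical window. Our starting point is the analysis by Boenkost and Tourniaire~\cite{BT} of a branching Brownian motion under negative selection. There, a structured critical population behaves like an unstructured one, with effective parameters given by Perron--Frobenius eigenvectors, because its structure relaxes much faster than its size. We show that this mechanism persists without the branching property.

The model and its effective parameters are introduced in Section~\ref{sec:model}, and the results are stated in Section~\ref{sec:results}. Sections~\ref{sec:interp} and~\ref{sec:previous} interpret them and compare them with the literature.

\subsection{The model}\label{sec:model}

Fix $d\geq3$. In the contact process with rate $\lambda$ on a graph, each infected vertex recovers at rate $1$ and infects each of its neighbours at rate $\lambda$. Let $\T$ be the $d$-regular tree, with root $o$, and let $\lambda_1$ be the infimum of the rates at which an infection started from $o$ survives forever with positive probability. We write $\xi^A_t$ for the infected set at time $t$ of the process on $\T$ with rate $\lambda_1$ started from $A$, and we abbreviate $\xi_t^x=\xi^{\{x\}}_t$ and $\xi_t=\xi_t^o$.

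A \emph{functional} is a real function $f$ of finite sets of vertices with $f(\emptyset)=0$. It is \emph{invariant} if it is unchanged by the automorphisms of $\T$. We write $f(o)$ for $f(\{o\})$, and
\[
P_tf(A)=\E[f(\xi^A_t)],\qquad \nabla_yf(A)=f(A\cup\{y\})-f(A\setminus\{y\}).
\]
Let $\nu_y(A)$ be the number of neighbours of $y$ in $A$ if $y\notin A$, and $0$ if $y\in A$. The vertex $y$ changes state at rate $c_y(A)=\ind_{\{y\in A\}}+\lambda_1\nu_y(A)$. Set
\[
\Ic f(A)=\sum_y\nu_y(A)\nabla_yf(A),\quad
\Lc f(A)=\lambda_1\Ic f(A)-\sum_{y\in A}\nabla_yf(A),\quad
\Qc f(A)=\sum_yc_y(A)\big(\nabla_yf(A)\big)^2 .
\]
Thus $\Lc$ is the generator, $\Ic$ is its derivative in $\lambda$, and $\Qc f$ is the rate of the quadratic variation of $f(\xi_t)$.

\paragraph{Criticality.} The only property of $\lambda_1$ that we use is the theorem of Morrow, Schinazi and Zhang~\cite{MSZ} (see also \cite[Part I, Section 4]{Lig99}): there is $M<\infty$ such that
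\begin{equation}\label{eq:MSZ}
1\leq \E|\xi_t|\leq M\quad\text{for all }t\geq0,\qquad\text{and}\qquad \rho(t):=\P(\xi_t\neq\emptyset)\to0\quad\text{as }t\to\infty .
\end{equation}

\paragraph{Perron--Frobenius type decomposition.} The role of the principal eigenfunction is played by a functional of the whole configuration.

\begin{proposition}\label{prop:h}
There are $m\in[1,M]$, $c>0$ and an invariant functional $h$ such that $h(o)=1$, $P_th=h$ for all $t$, and, for every finite $A\subset \T$,
\[
c|A|\leq h(A)\leq|A|,\qquad \lim_{t\to\infty}\E|\xi_t^A|=m\,h(A).
\]
\end{proposition}

We call $h(A)$ the \emph{reproductive value} of $A$. It is not a sum over the points of $A$, since nearby points share part of their descendants.

\begin{proposition}\label{prop:sigma}
The following limits exist and belong to $(0,\infty)$:
\[
\sigma^2:=\lim_{t\to\infty}\E[\Qc h(\xi_t)],\qquad \beta:=\lim_{t\to\infty}\E[\Ic h(\xi_t)].
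\]
In particular, $\E[h(\xi_t)^2]\sim\sigma^2t$.
\end{proposition}

We call $\sigma^2$ the \emph{reproductive variance}. The constants $m$, $\sigma^2$ and $\beta$ depend only on $d$. Both propositions are proved in Section~\ref{sec:relax}.

\paragraph{The critical window.} Let $(G_n)$ be a sequence of simple $d$-regular graphs, where $G_n$ has $n$ vertices. Let $(W_r)_{r\geq0}$ be the non-backtracking random walk on $G_n$, started from a uniform vertex. We assume that, for some $\varepsilon>0$ and all large $n$:
\begin{itemize}
\item[(G1)] all eigenvalues of the adjacency matrix except one have modulus at most $d-\varepsilon$;
\item[(G2)] $\P(W_r=W_0)\leq n^{-9/10}$ for all $r\geq1$.
\end{itemize}

\begin{proposition}\label{prop:rrg}
There is $\varepsilon>0$ such that the uniform random $d$-regular graph on $n$ vertices satisfies (G1) and (G2) with probability tending to $1$.
\end{proposition}

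The proof is given in Appendix~\ref{sec:app}. We denote by $X=X^n$ the contact process on $G_n$ with rate $\lambda_n$, where
\begin{equation}\label{eq:window}
\theta_n:=\sqrt n\,(\lambda_n-\lambda_1)\to\theta\in\mathbb R .
\end{equation}

\subsection{Main results}\label{sec:results}

We begin with the critical process on the tree.

\begin{theorem}[Kolmogorov estimate]\label{th:K}
For every finite $A\subset\T$,
\[
t\,\P(\xi^A_t\neq\emptyset)\to\frac{2}{\sigma^2}\,h(A),\qquad\text{as }t\to\infty .
\]
\end{theorem}

\begin{theorem}[Yaglom law]\label{th:Y}
Let $A\subset\T$ be finite and non-empty. Given $\{\xi^A_t\neq\emptyset\}$, the variable $|\xi_t^A|/t$ converges in law, as $t\to\infty$, to an exponential variable with mean $m\sigma^2/2$.
\end{theorem}

On $G_n$, unrelated parts of the infection also meet, and this produces a quadratic drift. The limit is the logistic Feller diffusion
\begin{equation}\label{eq:SDE}
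dZ_t=\Big(\beta\theta Z_t-\frac{\sigma^2}{2}Z_t^2\Big)dt+\sigma\sqrt{mZ_t}\,dB_t ,
\end{equation}
where $B$ is a standard Brownian motion. We recall that the solution $Z^z$ started from $z$ is unique, is non-decreasing in $z$, and is absorbed at $0$. Infinity is an entrance boundary: as $z\uparrow\infty$, the process $Z^z$ increases to a diffusion $Z^\infty$ which is finite and continuous on $(0,\infty)$, has the same transition kernel, and hits $0$ at a finite time $\zeta>0$; see~\cite{Lam}.

\begin{theorem}[Scaling limit]\label{th:SL}
Assume (G1), (G2) and \eqref{eq:window}, and let all vertices be infected at time $0$. Then
\[
\Big(n^{-1/2}\,\big|X^n_{t\sqrt n}\big|\Big)_{t>0}\to (Z^\infty_t)_{t>0},\qquad\text{as }n\to\infty,
\]
in law, for the topology of uniform convergence on compact subsets of $(0,\infty)$.
\end{theorem}

\begin{theorem}[Extinction time]\label{th:E}
Under the same assumptions, let $\tau_n=\inf\{t:X^n_t=\emptyset\}$. Then $\tau_n/\sqrt n$ converges to $\zeta$ in law and with all its moments. In particular, for $\lambda_n=\lambda_1$,
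\[
\E[\tau_n]\sim\frac{\pi^{3/2}}{\sigma^2\sqrt{2m}}\,\sqrt n .
\]
\end{theorem}

\begin{rem}
By Proposition~\ref{prop:rrg}, Theorems~\ref{th:SL} and~\ref{th:E} apply to random regular graphs in the quenched sense: the conditional laws and moments given the graph converge in probability.
\end{rem}

\subsection{Epidemiological interpretation}\label{sec:interp}

Consider a critical SIS epidemic in a well-mixed population of size $N_e$, with recovery rate $\gamma$. When $I$ individuals are infected, with $I\ll N_e$, the infinitesimal mean and variance of $I$ are close to $-\gamma I^2/N_e$ and $2\gamma I$. For $\theta=0$, Theorem~\ref{th:SL} says that $|X_t|/m$ behaves in the same way, with
\[
N_e=n/m\qquad\text{and}\qquad\gamma=\sigma^2/2 .
\]
The sparse contact network is therefore summarised by an effective population size and an effective generation time. Both are determined by the tree alone.

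\subsection{Connection with previous work}\label{sec:previous}

The study of the contact process on trees was initiated by Pemantle~\cite{Pem}. Together with the work of Liggett~\cite{Lig96} and Stacey~\cite{Sta}, his results show that $\lambda_1$ lies strictly below the threshold for local survival. Wu~\cite{Wu} and Schonmann~\cite{Sch} verified the triangle condition at $\lambda_1$, which gives mean-field critical exponents in the sense of bounds up to constants~\cite{BW}. Exact asymptotics of the type of Theorems~\ref{th:K} and~\ref{th:Y} were obtained for sufficiently spread-out processes on lattices of dimension greater than four, by van der Hofstad and Sakai~\cite{HS} and van der Hofstad and Holmes~\cite{HH}. They rest on the lace expansion, which needs a small parameter. There is no such parameter on a tree of fixed degree. Harmonic functionals and their dual eigenmeasures were studied by Swart~\cite{Sw}, and Sturm and Swart~\cite{SS} proved uniqueness and convergence in the subcritical phase.

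On random regular graphs, the closest results are those of \cite{LS,MV} for fixed $\lambda\neq\lambda_1$; see also Fernley~\cite{Fer} for the second phase transition. We borrow from \cite{MV} the comparison with the universal cover. On the complete graph, where the number of infected vertices is itself a Markov chain, the critical scaling is due to Dolgoarshinnykh and Lalley~\cite{DL}; see also Foxall~\cite{Fox}. The critical window of percolation on random regular graphs was described by Nachmias and Peres~\cite{NP}. In that model the cluster on the tree is a Galton--Watson tree and the critical point is explicit.

From~\cite{BT} we take the overall strategy. One shows that the probability of a rare event is asymptotically of the form $a(t)h$, with a relaxation time much shorter than the time of evolution, and one then obtains the closed equation $\dot a\approx-\sigma^2a^2/2$. In~\cite{BT}, this extends an argument of Powell~\cite{Pow} to a growing family of domains. An approximate equation of the same form was used by van den Berg and Kesten~\cite{BK} for coalescing random walks. The spectral decomposition and the many-to-few formula of~\cite{BT} require the branching property. We replace the former with a Doeblin argument based on isolated particles, and the latter with a decomposition into distant families.

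\section{Outline of the proof}\label{sec:outline}

\subsection{Graphical construction and notation}

We use the usual construction from Poisson recovery marks and infection arrows~\cite{Lig99}. On any graph, it gives additivity and self-duality:
\[
\xi^A_t=\bigcup_{x\in A}\xi^x_t,\qquad \P(\xi^A_t\cap B\neq\emptyset)=\P(\xi^B_t\cap A\neq\emptyset).
\]
Counting sequences of arrows shows that, at rate $\lambda$ and for integers $k\geq e^2\lambda dt$,
\begin{equation}\label{eq:speed}
\P(\text{some infection path from $x$ uses at least $k$ arrows during }[0,t])\leq\frac{(\lambda dt)^k}{k!}\leq e^{-k}.
\end{equation}
The size of the process is dominated by a Yule process, so Dynkin's formula applies to all functionals of polynomial growth.

The ball of radius $R$ around $o$ is denoted by $\B_R$. The \emph{hull} of a subset of $\T$ is the smallest subtree containing it. Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $d$ and on parameters that have been declared fixed. For a functional $f$, let
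\[
\|f\|=\sup_{x,A}|\nabla_xf(A)|,\qquad \omega_r(f)=\sup\big\{|\nabla_x\nabla_yf(A)|:\ A\text{ finite},\ \dist(x,y)>r\big\}.
\]
By additivity and \eqref{eq:MSZ}, $\|P_tf\|\leq M\|f\|$.

\subsection{Relaxation and the Riccati expansion}

The first of our two main estimates states that $P_T$ is almost of rank one on functionals that are almost additive at long range.

\begin{proposition}[Relaxation]\label{prop:relax}
Fix $K\geq1$. For all large $T$, all invariant functionals $f$ with $\|f\|<\infty$ and all finite $A$,
\[
\big|P_Tf(A)-P_Tf(o)\,h(A)\big|\leq T^2\Big(\|f\|\,T^{-K/2}+\omega_{K\log T}(f)\Big)|A|^2 .
\]
\end{proposition}

\begin{definition}
A random set $\eta\subset\T$ is $(C_0,c_0)$-\emph{mixing} if its law is invariant under automorphisms and, for all finite $B,B'$ whose hulls are at distance $r\geq1$,
\[
\big|\Cov\big(\ind_{\{\eta\cap B\neq\emptyset\}},\ind_{\{\eta\cap B'\neq\emptyset\}}\big)\big|\leq C_0|B||B'|e^{-c_0r}.
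\]
Its \emph{hitting functional} is $u(B)=\P(\eta\cap B\neq\emptyset)$, and its \emph{density} is $u(o)$.
\end{definition}

By duality, $P_tu$ is the hitting functional at time $t$ of the contact process started from $\eta$. To a small number $a>0$ we attach the time scales
\begin{equation}\label{eq:scales}
T=a^{-1/100},\qquad S=T^7,\qquad\text{so that }1\ll T\ll S\ll 1/a .
\end{equation}

\begin{proposition}[Riccati expansion]\label{prop:ric}
Fix $\Lambda,C_0,c_0>0$. Let $\eta$ be $(C_0,c_0)$-mixing with density at most $\Lambda a$, and put $\alpha=P_Tu(o)\leq M\Lambda a$. As $a\to0$, uniformly in $\eta$ and in $t\in[S,3S]$,
\begin{align}
P_tu(B)&=\alpha h(B)+o(a)\quad\text{for each fixed finite }B,\label{eq:ric1}\\
P_tu(o)&=\alpha-\frac{\sigma^2}{2}\alpha^2t+o(a^2S).\label{eq:ric2}
\end{align}
\end{proposition}

\subsection{Heuristics}

\paragraph{Isolated particles.} Two infection paths that do not merge move apart at linear speed. At criticality, the probability that a family consists of a single particle at time $t$ decays more slowly than any exponential. It follows that, whatever the initial set, a fraction $e^{-o(r)}$ of the population is soon at distance more than $r$ from all other particles. An invariant functional gives the same value to each of these particles, up to an error that is exponentially small in $r$. This is a Doeblin condition, and it leads to Proposition~\ref{prop:relax}.

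\paragraph{The Kolmogorov estimate.} At time $S$, the set $\xi_S$ splits into many small and distant families, which hit a sparse mixing set almost independently. This suggests that $P_Tu(\xi_S)\approx1-e^{-\alpha h(\xi_S)}$. Since $h(\xi_t)$ is a martingale with variance close to $\sigma^2t$, a second-order expansion gives \eqref{eq:ric2}. Iterating this expansion yields Theorems~\ref{th:K} and~\ref{th:Y}.

\paragraph{Finite graphs.} Pull back a subset of $G_n$ by a random covering map $\T\to G_n$. Whatever the subset, the result is a mixing subset of $\T$. By duality, \eqref{eq:ric2} then computes the drift of a smoothed version of $|X_t|$, and \eqref{eq:ric1} computes its quadratic variation.

\section{Two-point estimates}\label{sec:two}

Let $p_t(x,y)=\P(y\in\xi^x_t)$, which is symmetric by duality, and let $J$ be the adjacency matrix. Define the kernels
\[
\Gamma_t=2\lambda_1M\int_0^tp_sJp_s\,ds,\qquad\Gamma=\Gamma_\infty .
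\]
The next lemma uses only the bound $\sup_{x,t}\E|\xi^x_t|\leq M$, so it will also apply on $G_n$.

\begin{lemma}\label{lem:two}
Let $x\neq y$ and $t\geq0$.
\begin{enumerate}
\item[(i)] For all $x',y'$, we have $\P(x'\in\xi^x_t,\ y'\in\xi^y_t\setminus\xi^x_t)\leq p_t(x,x')p_t(y,y')$.
\item[(ii)] $\E|\xi^x_t\cap\xi^y_t|\leq\Gamma_t(x,y)$.
\item[(iii)] For every functional $f$,
\[
|\nabla_x\nabla_yP_tf|\leq\|f\|\,\Gamma_t(x,y)+\sum_{x'\neq y'}p_t(x,x')p_t(y,y')\sup_A|\nabla_{x'}\nabla_{y'}f(A)| .
\]
\item[(iv)] Let $B,B'$ be finite and disjoint. One can couple $\xi^{B\cup B'}$ with independent processes started from $B$ and $B'$ so that it is their disjoint union at all times, except on an event of probability at most $\sum_{x\in B,y\in B'}\Gamma(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two independent graphical constructions. Run a process from $B$ with the first. Run a process from $B'$ with the second, but delete its particles whenever they lie on a vertex occupied by the first process. The pair has the same transition rates as $(\xi^B,\xi^{B'}\setminus\xi^B)$, and its second component is contained in a copy of $\xi^{B'}$ that is independent of the first. This proves (i). No deletion occurs before the two independent copies intersect. An intersection requires an arrow between adjacent vertices occupied by different copies. The expected number of such arrows is at most $2\lambda_1\sum_{x\in B,y\in B'}\int_0^\infty(p_sJp_s)(x,y)ds$, which proves (iv).

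A vertex enters $\xi^x\cap\xi^y$ either through an arrow issued from $\xi^x\cap\xi^y$, or through an arrow between $\xi^x\setminus\xi^y$ and $\xi^y\setminus\xi^x$. By (i), arrows of the second kind occur at time $s$ at mean rate at most $2\lambda_1(p_sJp_s)(x,y)$. Each of them has on average at most $M$ descendants at time $t$. This gives (ii).

For (iii), we may assume that $x,y\notin A$. Put $U=\xi^A_t\cup(\xi^x_t\cap\xi^y_t)$, $D=\xi^x_t\setminus U$ and $D'=\xi^y_t\setminus U$. These sets are disjoint, and
\[
\nabla_x\nabla_yP_tf(A)=\E\big[f(U\cup D\cup D')-f(U\cup D)-f(U\cup D')+f(U)\big]-\E\big[f(U)-f(\xi^A_t)\big].
\]
The first bracket is a telescoping sum of terms $\nabla_{x'}\nabla_{y'}f$, one for each $(x',y')\in D\times D'$. We bound its expectation by (i), and the second expectation by (ii).
\end{proof}

We now work on $\T$, where the kernels above are radial. For a radial kernel $k$, let $k[r]$ be the sum of $k(o,y)$ over the sphere of radius $r$. Let $\|\cdot\|_\op$ be the operator norm on $\ell^2(\T)$, and let $J_r(x,y)=\ind_{\{\dist(x,y)\leq r\}}$.

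\begin{lemma}\label{lem:kernel}
There is $K_0\geq1$ such that
\begin{equation}\label{eq:sep}
\|p_tJ_rp_t\|_\op\leq Ce^{-r}\qquad\text{for all }r\geq1,\ t\geq K_0r .
\end{equation}
Moreover, $\sum_r\Gamma_t[r]\leq Ct$, $\Gamma[r]\leq C(r+1)$ and $\|\Gamma\|_\op<\infty$. Finally, for $R\geq0$ and finite $A$,
\begin{equation}\label{eq:Gamma}
\Gamma(x,y)\leq Ce^{-\dist(x,y)/2},\qquad\sum_{\substack{x,y\in A\\ \dist(x,y)>R}}\Gamma(x,y)\leq Ce^{-cR}|A| .
\end{equation}
\end{lemma}

\begin{proof}
We use the classical weight function of \cite[Part I, Section 4]{Lig99}. Choose a height $\ell:\T\to\mathbb Z$ such that each vertex has one neighbour one level below it and $d-1$ neighbours one level above it. In a sphere of radius $r$, the proportion of vertices at relative height $r-2j$ is at most $(d-1)^{-j}$. The Schur test with the weight $(d-1)^{-\ell/2}$ therefore gives, for every radial $k\geq0$,
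\begin{equation}\label{eq:schur}
\|k\|_\op\leq\sum_{r\geq0}k[r]\,(r+1)(d-1)^{-r/2}.
\end{equation}
We have $p_t[r]\leq\min(M,|\B_r|\rho(t))$, so \eqref{eq:MSZ} and dominated convergence show that $\|p_t\|_\op\to0$. Since $p_{t+s}\leq p_tp_s$ entrywise and $\|p_t\|_\op\leq M$, it follows that $\|p_t\|_\op\leq Ce^{-ct}$. As $\|J_r\|_\op\leq C(d-1)^r$, we obtain \eqref{eq:sep}.

The kernel $p_sJp_s$ has row sums at most $dM^2$ and entries at most $Ce^{-cs}$. Hence $\sum_r\Gamma_t[r]\leq Ct$, and
\[
\Gamma[r]\leq C\int_0^\infty\min\big(1,(d-1)^re^{-cs}\big)ds\leq C(r+1).
\]
Dividing by the size of the sphere gives the first bound in \eqref{eq:Gamma}. The other claims follow from \eqref{eq:schur}, applied to $\Gamma$ and to $\Gamma\ind_{\{\dist>R\}}$.
\end{proof}

\section{Reproductive value and mixing time}\label{sec:relax}

\subsection{A harmonic functional}

Let $|\cdot|$ denote the cardinality functional. By a diagonal argument, $t^{-1}\int_0^tP_s|\cdot|\,ds$ converges pointwise along some sequence $t\to\infty$. We define $h$ as this limit divided by its value at $\{o\}$, which lies in $[1,M]$.

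\begin{lemma}\label{lem:h}
The functional $h$ is invariant and satisfies
\[
P_th=h,\qquad0\leq\nabla_xh\leq1,\qquad|\nabla_x\nabla_yh|\leq\Gamma(x,y)\ \ (x\neq y),\qquad c|A|\leq h(A)\leq|A| .
\]
Moreover, for all $t\geq0$ and integers $k\geq1$,
\begin{equation}\label{eq:mom}
P_t(h^2)\leq h^2+Cth,\qquad\E|\xi^A_t|^k\leq C_k|A|(|A|+t)^{k-1},\qquad\rho(t)\geq\frac{c}{1+t}.
\end{equation}
\end{lemma}

\begin{proof}
We have $0\leq\nabla_xP_s|\cdot|\leq\E|\xi_s|$ and, by Lemma~\ref{lem:two}(iii), $|\nabla_x\nabla_yP_s|\cdot||\leq\Gamma(x,y)$. These bounds pass to the limit, and $P_th=h$ follows by dominated convergence. Choose $R$ so that the constant $Ce^{-cR}$ in \eqref{eq:Gamma} is at most $1/2$. Any finite $A$ has a subset $A'$ with $|A'|\geq|A|/|\B_R|$ whose points are at mutual distances greater than $R$. Then
\[
h(A)\geq h(A')\geq|A'|-\sum_{x\neq y\in A'}\Gamma(x,y)\geq|A'|/2 .
\]
The martingale $h(\xi^A_t)$ has jumps of size at most $1$, which occur at total rate at most $Ch(\xi^A_t)$. Hence $\Lc(h^k)\leq C_kh^{k-1}$ for $k\geq2$, and the first two bounds in \eqref{eq:mom} follow by induction on $k$. The last one follows from $1=(\E[h(\xi_t)])^2\leq\rho(t)\E[h(\xi_t)^2]$.
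\end{proof}

\subsection{Isolated particles}

Let $I_r(A)$ be the set of points of $A$ that are at distance more than $r$ from all other points of $A$.

\begin{lemma}\label{lem:iso}
There are numbers $\iota_r\in(0,1]$, with $\iota_r=e^{-o(r)}$ as $r\to\infty$, such that for all large $r$ and all finite $A$,
\[
\E\big|I_r(\xi^A_{K_0r})\big|\geq\iota_r|A| .
\]
\end{lemma}

\begin{proof}
Let $q(t)=\P(|\xi_t|=1)$. By the Markov property, $q(t+s)\geq q(t)q(s)$. Fekete's lemma provides $\gamma\geq0$ such that $t^{-1}\log q(t)\to-\gamma$ and $q(t)\leq e^{-\gamma t}$ for all $t$. Extinction occurs at rate $1$ from singletons and from no other state, so $\rho(t)=\int_t^\infty q(s)ds$. The lower bound on $\rho$ in \eqref{eq:mom} forces $\gamma=0$, that is, $q(t)=e^{-o(t)}$.

Put $t=K_0r$, and let $A'$ be the set of $x\in A$ such that $\xi^x_t$ is a single point belonging to $I_r(\xi_t^A)$. Suppose that $\xi^x_t=\{x'\}$ and $x\notin A'$. Then there are $y\in A$ and $y'\in\xi^y_t\setminus\xi^x_t$ with $\dist(x',y')\leq r$. By Lemma~\ref{lem:two}(i) and \eqref{eq:sep}, for large $r$,
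\[
\E|A'|\geq\big(q(t)-Ce^{-r}\big)|A|\geq q(t)|A|/2 .
\]
Several points of $A'$ may have the same descendant. Let $N(z)$ be the number of $x\in A$ with $z\in\xi^x_t$. Then $|A'|\leq\sum_{z\in I_r(\xi^A_t)}N(z)$, while Lemma~\ref{lem:two}(ii) gives
\[
\E\sum_zN(z)^2=\sum_{x,y\in A}\E|\xi^x_t\cap\xi^y_t|\leq(M+\|\Gamma\|_\op)|A| .
\]
By the Cauchy--Schwarz inequality, $\E|I_r(\xi^A_t)|\geq c\,q(t)^2|A|$.
\end{proof}

\subsection{Proofs of Proposition~\ref{prop:relax} and Proposition~\ref{prop:h}}

\begin{proof}[Proof of Proposition~\ref{prop:relax}]
Set $r=K\log T$, $t=K_0r$, $k_*=\lfloor T/t\rfloor-1$ and $\delta=\|f\|e^{-r/2}+\omega_r(f)$. For $0\leq k\leq k_*$, let
\[
f_k=P_{T-(k_*-k)t}f,\qquad g_k=f_k-f_k(o)h .
\]
All these times are at least $t$. We apply Lemma~\ref{lem:two}(iii) with $|\nabla_{x'}\nabla_{y'}f|\leq2\|f\|J_r(x',y')+\omega_r(f)$. In view of \eqref{eq:sep} and \eqref{eq:Gamma}, this gives $\omega_r(f_k)\leq C\delta$. Since $\omega_r(h)\leq Ce^{-r/2}$, we obtain
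\[
g_k(o)=0,\qquad|g_k|\leq C\|f\|h,\qquad\omega_r(g_k)\leq C\delta .
\]
If $g$ is invariant and $x$ is at distance more than $r$ from $A'$, then $|\nabla_xg(A')-g(o)|\leq|A'|\,\omega_r(g)$. Adding the points of $I=I_r(A)$ one at a time, we deduce that
\begin{equation}\label{eq:remove}
|g_k(A)-g_k(A\setminus I)|\leq C\delta\,h(A)^2,\qquad h(A\setminus I)\leq h(A)-|I|+Ce^{-r/2}h(A)^2 .
\end{equation}

Let $D=C_1\delta$, where $C_1$ is a large constant. For each sign, let $x_k^\pm$ be the smallest non-negative number such that
\[
\pm g_k\leq x_k^\pm h+kDh^2 .
\]
Note that $x^\pm_k\leq C\|f\|$, whatever the value of $C_1$. We use this inequality at $A\setminus I$ and combine it with \eqref{eq:remove} and $h(A\setminus I)\leq h(A)$. For $C_1$ large enough,
\[
\pm g_k(A)\leq x_k^\pm\big(h(A)-|I_r(A)|\big)+(k+1)Dh(A)^2 .
\]
Now apply $P_t$. By Lemma~\ref{lem:iso}, \eqref{eq:mom} and $(k+1)t\leq T$,
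\begin{equation}\label{eq:step}
\pm P_tg_k\leq\big((1-\iota_r)x_k^\pm+C_2TD\big)h+(k+1)Dh^2 .
\end{equation}
For $k<k_*$ we have $g_{k+1}=P_tg_k-\gamma_kh$, where $\gamma_k=P_tg_k(o)$. Evaluating \eqref{eq:step} at $\{o\}$ shows that the two numbers
\[
(1-\iota_r)x_k^\pm+(C_2+1)TD\mp\gamma_k
\]
are non-negative. By \eqref{eq:step}, they are therefore upper bounds for $x^\pm_{k+1}$. The term $\gamma_k$ cancels in their sum, so $s_k=x_k^++x_k^-$ satisfies $s_{k+1}\leq(1-\iota_r)s_k+CT\delta$. Hence
\[
s_{k_*}\leq C\|f\|e^{-\iota_rk_*}+CT\delta/\iota_r .
\]
As $\iota_r=T^{-o(1)}$, we have $\iota_rk_*\geq r$ for large $T$, and thus $s_{k_*}\leq T^{1+o(1)}\delta$. We conclude that $|g_{k_*}(A)|\leq(s_{k_*}+k_*D)|A|^2\leq T^2\delta|A|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:h}]
Apply Proposition~\ref{prop:relax} with $K=8$ and $f=|\cdot|$, for which $\omega_r(f)=0$. With $m(t)=\E|\xi_t|$, this reads
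\[
\big|\E|\xi^A_T|-m(T)h(A)\big|\leq T^{-2}|A|^2 .
\]
Averaging over $A=\xi_s$ with $s\leq T$ and using \eqref{eq:mom}, we get $|m(T+s)-m(T)|\leq C/T$. Summing over dyadic values of $T$ shows that $m(t)$ converges to some $m\in[1,M]$. The last display and Lemma~\ref{lem:h} give the result.
\end{proof}

\subsection{The reproductive variance (Proof of Proposition~\ref{prop:sigma})}\label{sec:var}

Call a functional $\varphi$ \emph{local} if $\varphi(A)$ depends only on $A\cap\B_R$, for some $R$, and is unchanged by the automorphisms that fix $o$. It then makes sense for infinite sets too. We denote by $\varphi_y$ its translate to the vertex $y$. By inclusion--exclusion, there is a unique finite expansion
\[
\varphi(A)=\sum_{B\neq\emptyset}\hat\varphi(B)\ind_{\{A\cap B\neq\emptyset\}},\qquad\text{and we set}\qquad\langle\varphi\rangle=\sum_B\hat\varphi(B)h(B).
\]
The linear form $\langle\cdot\rangle$ plays the role of the left Perron--Frobenius eigenvector. Indeed, let $g_y$ be a uniform automorphism sending $o$ to $y$, independent of the process. For each $x$, the point $g_yx$ is uniform on a sphere centred at $y$, so $\sum_y\P(g_yx=o)=1$. By duality and Proposition~\ref{prop:h},
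\begin{equation}\label{eq:left}
\E\sum_y\varphi_y(\xi_t)=\sum_B\hat\varphi(B)\sum_y\P(o\in g_y\xi^B_t)=\sum_B\hat\varphi(B)\,\E|\xi^B_t|\ \xrightarrow{t\to\infty}\ m\langle\varphi\rangle .
\end{equation}

For $R\geq1$, consider the local functionals
\[
\varphi^R(A)=c_o(A)\big(\nabla_oh(A\cap\B_R)\big)^2,\qquad\psi^R(A)=\nu_o(A)\nabla_oh(A\cap\B_R).
\]
Deleting the points of $A$ at distance more than $R$ from $y$ changes $\nabla_yh(A)$ by at most the sum of $\Gamma(y,z)$ over the deleted points $z$. The rates $c_y(A)$ and $\nu_y(A)$ are bounded and vanish outside the $1$-neighbourhood of $A$, which has at most $(d+1)|A|$ points. Applying \eqref{eq:Gamma} to this neighbourhood, we find
\[
\Big|\Qc h(A)-\sum_y\varphi^R_y(A)\Big|+\Big|\Ic h(A)-\sum_y\psi^R_y(A)\Big|\leq Ce^{-cR}|A| .
\]
Together with \eqref{eq:MSZ} and \eqref{eq:left}, this shows that the limits $\sigma^2$ and $\beta$ exist, and that
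\begin{equation}\label{eq:const}
\big|\sigma^2-m\langle\varphi^R\rangle\big|+\big|\beta-m\langle\psi^R\rangle\big|\leq Ce^{-cR}.
\end{equation}

It remains to prove positivity. As $\Lc h=0$, we have $\lambda_1\Ic h(A)=\sum_{y\in A}\nabla_yh(A)$. Since $0\leq\nabla_yh\leq1$, it follows from \eqref{eq:Gamma} that
\[
\min\big(\Qc h(A),\lambda_1\Ic h(A)\big)\geq\sum_{y\in I_R(A)}(\nabla_yh(A))^2\geq|I_R(A)|-Ce^{-cR}|A| .
\]
For large $R$ and $t\geq K_0R$, Lemma~\ref{lem:iso} and \eqref{eq:MSZ} give $\E|I_R(\xi_t)|\geq\iota_R$. Thus $\sigma^2$ and $\lambda_1\beta$ are at least $\iota_R-Ce^{-cR}$, which is positive for large $R$. Finally, $\E[h(\xi_t)^2]=1+\int_0^t\E[\Qc h(\xi_s)]ds\sim\sigma^2t$. \qed

\section{The Riccati expansion (Proof of Proposition~\ref{prop:ric})}\label{sec:ric}

We first bound the number of pairs of nearby particles.

\begin{lemma}\label{lem:pairs}
For all $s\geq0$ and $r\geq1$, we have $\E\sum_{x,y\in\xi_s}J_r(x,y)\leq Cr$.
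\end{lemma}

\begin{proof}
Let $t=K_0r$. If $s\leq t$, use \eqref{eq:mom}. Otherwise, condition on $\xi_{s-t}=A$. The pairs that lie in a common set $\xi^z_t$, with $z\in A$, contribute at most $|A|\,\E|\xi_t|^2\leq Cr|A|$. The other pairs contribute at most $C|A|$, by Lemma~\ref{lem:two}(i) and \eqref{eq:sep}. Finally, $\E|\xi_{s-t}|\leq M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ric}]
Let $\eta_T$ be the contact process at time $T$ started from $\eta$. Its hitting functional is $v=P_Tu$, and $v(B)\leq\alpha|B|\leq Ca|B|$.

\textit{Step 1: First order.} We have $\|u\|\leq\Lambda a$ and $|\nabla_x\nabla_yu|\leq\P(x,y\in\eta)$, so that $\omega_r(u)\leq\Lambda^2a^2+C_0e^{-c_0r}$. Proposition~\ref{prop:relax} with $K=200\max(1,1/c_0)$ gives
\begin{equation}\label{eq:first}
|v(B)-\alpha h(B)|\leq Ca^2T^2|B|^2 .
\end{equation}
Applying $P_{t-T}$ and using \eqref{eq:mom}, we get $|P_tu(B)-\alpha h(B)|\leq Ca^2T^2S|B|^2$. This proves \eqref{eq:ric1}.

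\textit{Step 2: Decorrelation at time $T$.} Let $B,B'$ have hulls at distance at least $T^2$. Run the dual processes from $B$ and $B'$ for time $T$, each confined to the $T^2/4$-neighbourhood of the corresponding hull. The confined processes are independent, and their hulls are at distance at least $T^2/2$. By \eqref{eq:speed}, confinement has no effect except with probability at most $(|B|+|B'|)e^{-T^2/4}$. Conditioning on the confined processes and using that $\eta$ is mixing, we obtain
\begin{equation}\label{eq:covT}
\big|\Cov\big(\ind_{\{\eta_T\cap B\neq\emptyset\}},\ind_{\{\eta_T\cap B'\neq\emptyset\}}\big)\big|\leq C|B||B'|e^{-T}.
\end{equation}
Note that $e^{-T}$ is smaller than any power of $a$. Among three points of $\T$ at mutual distances greater than $2T^2$, the one farthest from their median is at distance at least $T^2$ from the path joining the other two. Moreover, $\ind_{\{x,y\in\eta_T\}}$ is a linear combination of the indicators that $\eta_T$ hits $\{x\}$, $\{y\}$ and $\{x,y\}$. So \eqref{eq:covT} shows that, for points at mutual distances greater than $2T^2$,
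\begin{equation}\label{eq:23}
\P(x,y\in\eta_T)\leq Ca^2,\qquad\P(x,y,z\in\eta_T)\leq Ca^3 .
\end{equation}

\textit{Step 3: Families.} Let $s=t-T$ and let $B=\xi_s$ be independent of $\eta_T$, so that $P_tu(o)=\E[v(B)]$. Enumerate $\xi_{s-T^3}$ as $z_1,z_2,\dots$. Let $B_i$ be the set of points of $B$ that descend from $z_i$ and from no $z_j$ with $j<i$. These sets partition $B$. Consider the event $\mathcal G$ on which
\begin{itemize}
\item distinct families are at distance greater than $2T^2$ from each other, and
\item each $B_i$ lies within distance $T^4$ of $z_i$.
\end{itemize}
Lemma~\ref{lem:two}(i) and \eqref{eq:sep} control the first condition, and \eqref{eq:speed} controls the second. They give $\P(\mathcal G^c)\leq Ce^{-T}$. Let $\Pi$ be the number of pairs in $B\times B$ at distance at most $5T^4$. By Lemma~\ref{lem:pairs}, $\E[\Pi]\leq CT^4$. On $\mathcal G$, we have $\sum_i|B_i|^2\leq\Pi$.

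\textit{Step 4: Second order.} Fix a realisation of the families in $\mathcal G$, and let $E_i=\{\eta_T\cap B_i\neq\emptyset\}$. By Bonferroni's inequalities and \eqref{eq:23},
\[
v(B)=\sum_iv(B_i)-\sum_{i<j}\P(E_i\cap E_j)+O(a^3|B|^3).
\]
If $\dist(z_i,z_j)>3T^4$, then \eqref{eq:covT} applies to $B_i$ and $B_j$. If not, all pairs in $B_i\times B_j$ are counted by $\Pi$, and both $\P(E_i\cap E_j)$ and $v(B_i)v(B_j)$ are $O(a^2|B_i||B_j|)$. Hence
\[
\sum_{i<j}\P(E_i\cap E_j)=\frac12\Big(\sum_iv(B_i)\Big)^2+O(a^2\Pi+a^3|B|^2).
\]
By Lemma~\ref{lem:h} and \eqref{eq:Gamma}, $|h(B)-\sum_ih(B_i)|\leq Ce^{-T^2}|B|^2$. With \eqref{eq:first}, this yields
\[
\sum_iv(B_i)=\alpha h(B)+O(a^2T^2\Pi+a^3|B|^2).
\]
Both $\sum_iv(B_i)$ and $\alpha h(B)$ are $O(a|B|)$, and $\Pi\leq|B|^2$. The last three displays therefore give, on $\mathcal G$,
\[
v(B)=\alpha h(B)-\frac{\alpha^2}{2}h(B)^2+O\big(a^2T^2\Pi+a^3T^2|B|^3\big).
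\]
On $\mathcal G^c$, the terms $v(B)$, $\alpha h(B)$ and $\alpha^2h(B)^2$ are $O(|B|^2)$. By \eqref{eq:mom} and the Cauchy--Schwarz inequality, their contribution to the expectation is smaller than any power of $a$. Since $\E[h(B)]=1$, we obtain
\[
P_tu(o)=\alpha-\frac{\alpha^2}{2}\E[h(\xi_s)^2]+O\big(a^2T^6+a^3T^2S^2\big).
\]
The error is $o(a^2S)$ by \eqref{eq:scales}, and $\E[h(\xi_s)^2]=\sigma^2t+o(S)$ by Proposition~\ref{prop:sigma}.
\end{proof}

\section{Convergence in the critical window}\label{sec:G}

Here we deduce Theorems~\ref{th:SL} and~\ref{th:E}. We use the bound $\rho(t)\leq C/(1+t)$ from Theorem~\ref{th:K}, whose proof in Section~\ref{sec:K} does not depend on the present section. We write $G=G_n$ and take $a=n^{-1/2}$ in \eqref{eq:scales}, so that $S=n^{7/200}$. A superscript $G$ refers to the process on $G$ with rate exactly $\lambda_1$, and we put
\[
F_t(\eta)=\E|\xi^{G,\eta}_t|,\qquad\eta\subset G .
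\]
The operators $\Lc$, $\Ic$ and $\Qc$ are defined on $G$ as on $\T$. The generator of $X$ is $\Lc+\theta_nn^{-1/2}\Ic$.

\subsection{Covering maps}

Let $\pi:\T\to G$ be a covering map and let $B\subset\T$ be finite. Keep one point of $B$ in each fibre of $\pi$ that meets $B$. Run the process on $\T$ from these points, but suppress every infection of a vertex whose fibre already contains an infected vertex. The image under $\pi$ is a contact process on $G$. This couples the two processes, at any common rate, so that
\begin{equation}\label{eq:cover}
\xi^{G,\pi B}_t\subset\pi\xi^B_t,\qquad\text{with equality if $\pi$ is injective on }\textstyle\bigcup_{s\leq t}\xi^B_s .
\end{equation}
In particular $F_t(\{x\})\leq M$. Hence $\|P^G_tf\|\leq M\|f\|$, and Lemma~\ref{lem:two} holds on $G$.

Let $N_r$ be the transition matrix of $r$ steps of the non-backtracking walk. Summing over fibres maps a radial kernel $k$ to $\sum_rk[r]N_r$ and preserves products. By \eqref{eq:cover}, we deduce that $\Gamma^G_t\leq\sum_r\Gamma_t[r]N_r$. In particular, the row sums of $\Gamma^G_t$ are at most $Ct$. Lemma~\ref{lem:nb} gives $\sum_{x,y\in\eta}N_r(x,y)\leq|\eta|^2/n+Ce^{-cr}|\eta|$. Since $N_r(x,y)=0$ when $\dist(x,y)>r$, Lemma~\ref{lem:kernel} implies that
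\begin{equation}\label{eq:GammaG}
\sum_{\substack{x,y\in\eta\\\dist(x,y)>R}}\Gamma^G_t(x,y)\leq Ce^{-cR}|\eta|+Ct\,\frac{|\eta|^2}{n}.
\end{equation}

From now on, $\pi$ is a uniform covering map, independent of everything else. That is, $\pi(o)$ is uniform, and $\pi$ is extended outwards by independent uniform bijections between the unused neighbours. Its restriction to any finite subtree is uniform among the locally injective homomorphisms into $G$. So its law is invariant under automorphisms of $\T$, and the image of a path is distributed as $W$.

For every fixed $\eta\subset G$, the set $\pi^{-1}\eta$ has density $|\eta|/n$ and is $(C_0,c_0)$-mixing, with constants depending only on $d$ and $\varepsilon$. To see this, condition on the image of the path joining two hulls. The images of the hulls become independent, with laws that depend only on the images of the first and the last edge of the path, respectively. Lemma~\ref{lem:nb} then bounds the covariance. We denote the hitting functional of $\pi^{-1}\eta$ by $u_\eta$.

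\begin{lemma}\label{lem:compare}
Fix a finite $B\subset\T$. For large $n$, there is $e_B:G\to[0,\infty)$ with $\sum_ye_B(y)\leq n^{1/3}$ such that, for all $t\leq3S$ and $\eta\subset G$,
\[
n\big|\P(\xi^{G,\pi B}_t\cap\eta\neq\emptyset)-P_tu_\eta(B)\big|\leq\sum_{y\in\eta}e_B(y),\qquad n\,\E\big|F_t(\pi B)-\E|\xi^B_t|\big|\leq n^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $\Rc=\bigcup_{s\leq3S}\xi^B_s$. The number of infections up to time $3S$ has a compensator bounded by $C\int_0^{3S}|\xi^B_s|ds$. Burkholder's inequality and \eqref{eq:mom} thus give $\E|\Rc|^3\leq CS^5$. Let $\mathcal E$ be the event that $\pi$ is not injective on $\Rc$. By (G2), $\P(\mathcal E\mid\Rc)\leq n^{-9/10}|\Rc|^2$, so that
\[
n\,\E\big[|\Rc|\ind_{\mathcal E}\big]\leq Cn^{1/10}S^5\leq n^{1/3}.
\]
Both claims follow from \eqref{eq:cover}, with $e_B(y)=n\P(\mathcal E,\ y\in\pi\Rc)$.
\end{proof}

\subsection{The reproductive value on the finite graph}

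The counterpart of $mh$ on $G$ is
\[
\Phi(\eta)=\frac1S\int_S^{2S}F_t(\eta)\,dt,\qquad\text{which satisfies }0\leq\nabla_y\Phi\leq M .
\]
For a local functional $\varphi$ on $\T$, let $\bar\varphi(\eta)=n\E[\varphi(\pi^{-1}\eta)]$. Then $\|\bar\varphi\|$ is bounded uniformly in $n$. The choice $\varphi(A)=\ind_{\{o\in A\}}$ gives $\bar\varphi(\eta)=|\eta|$ and $\langle\varphi\rangle=1$. Write $e(\eta)=\sum_{y\in\eta}e_{\{o\}}(y)$.

\begin{lemma}\label{lem:Phi}
Fix $\Lambda>0$, a local functional $\varphi$ and $R\geq1$. As $n\to\infty$, uniformly over $|\eta|\leq\Lambda\sqrt n$,
\begin{align}
&\Lc\Phi(\eta)=-\frac{\sigma^2}{2n}\Phi(\eta)^2+o(1)+O(e(\eta)),\label{eq:drift}\\
&P^G_S\big(\bar\varphi-\langle\varphi\rangle\Phi\big)(\eta)=o(\sqrt n),\label{eq:loceq}\\
&\big|\Qc\Phi(\eta)-m^2\bar\varphi^R(\eta)\big|+\big|\Ic\Phi(\eta)-m\bar\psi^R(\eta)\big|\leq Ce^{-cR}|\eta|+o(\sqrt n),\label{eq:grad}
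\end{align}
where $C$ and $c$ do not depend on $R$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:ric} to $\pi^{-1}\eta$. By duality, $F_t(\eta)=n\P(\xi^{G,\pi(o)}_t\cap\eta\neq\emptyset)$. As $na^2=1$, Lemma~\ref{lem:compare} and \eqref{eq:ric2} give, for $t\in[S,3S]$,
\[
F_t(\eta)=n\alpha-\frac{\sigma^2}{2}n\alpha^2t+o(S)+O(e(\eta)).
\]
In particular, both $\Phi(\eta)$ and $P^G_S\Phi(\eta)$ equal $n\alpha+o(\sqrt n)$. Since $\Lc\Phi=(F_{2S}-F_S)/S$, we get \eqref{eq:drift}. In the same way, duality, Lemma~\ref{lem:compare} and \eqref{eq:ric1} give
\[
P^G_S\bar\varphi(\eta)=n\sum_B\hat\varphi(B)\,\P(\xi^{G,\pi B}_S\cap\eta\neq\emptyset)=n\alpha\langle\varphi\rangle+o(\sqrt n),
\]
which proves \eqref{eq:loceq}.

For \eqref{eq:grad}, first replace $\eta$, in each term $\nabla_y\Phi(\eta)$, by its intersection with the ball of radius $R$ around $y$. We have $|\nabla_y\nabla_z\Phi|\leq\Gamma^G_{2S}(y,z)$. By \eqref{eq:GammaG}, applied to the $1$-neighbourhood of $\eta$, this changes $\Qc\Phi$ and $\Ic\Phi$ by at most $Ce^{-cR}|\eta|+O(S)$.

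Next, write the sum over $y$ as $n$ times an expectation with $y=\pi(o)$, and let $A=\B_R\cap\pi^{-1}\eta$. The truncated set is $\pi A$, and the rates at $y$ are $c_o(A)$ and $\nu_o(A)$. By (G2), the event that $\pi$ is not injective on $\B_R$ contributes $O(n^{1/10})$. Outside this event,
\[
\nabla_{\pi(o)}\Phi(\pi A)=\Phi\big(\pi(A\cup\{o\})\big)-\Phi\big(\pi(A\setminus\{o\})\big).
\]
We apply Lemma~\ref{lem:compare} to each of the finitely many $B\subset\B_R$. At a total cost $O(n^{1/3})$, it allows us to replace $\Phi(\pi B)$ by $S^{-1}\int_S^{2S}\E|\xi^B_t|dt=mh(B)+o(1)$. The last error is multiplied by $n\E[c_o(A)+\nu_o(A)]\leq C|\eta|$. What remains is $m^2\bar\varphi^R(\eta)$ for $\Qc\Phi$, and $m\bar\psi^R(\eta)$ for $\Ic\Phi$.
\end{proof}

\begin{lemma}\label{lem:surv}
Fix $t_0>0$. For large $n$, every deterministic initial set $X_0$, every $y\in G$ and every $s\leq t_0\sqrt n$,
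\[
\P(y\in X_s)\leq\frac{C}{1+s},\qquad\P(X_s\neq\emptyset)\leq\frac{C|X_0|}{1+s}.
\]
\end{lemma}

\begin{proof}
By duality, additivity and \eqref{eq:cover}, it suffices to bound the probability $\rho_n(s)$ that the process on $\T$ with rate $\lambda_n$ survives up to time $s$. By monotonicity, we may assume that $\lambda_n>\lambda_1$ and $s\geq1$. Let $k=\lceil C_3s\rceil$, with $C_3$ large. By \eqref{eq:speed}, with probability at least $\rho_n(s)-e^{-k}$ there is a surviving path with at most $k$ arrows. Keeping each arrow with probability $\lambda_1/\lambda_n$ produces the critical process, so
\[
\rho(s)\geq(\lambda_1/\lambda_n)^k\big(\rho_n(s)-e^{-k}\big).
\]
By \eqref{eq:window}, $(\lambda_1/\lambda_n)^k$ is bounded away from $0$. We conclude with Theorem~\ref{th:K}.
\end{proof}

\subsection{Diffusion approximation}

Set $Y^n_t=n^{-1/2}\Phi(X_{t\sqrt n})$ and $Z^n_t=n^{-1/2}|X_{t\sqrt n}|$.

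\begin{proposition}\label{prop:diff}
Assume that $(Z^n_0)$ is tight and that $Y^n_0$ converges in law. Then $Y^n$ converges in law, locally uniformly on $[0,\infty)$, to the solution of \eqref{eq:SDE} with the limiting initial law. Moreover, $Z^n-Y^n\to0$ in probability, locally uniformly on $(0,\infty)$.
\end{proposition}

\begin{proof}
Fix $t_0,\Lambda>0$, and let $V$ be the minimum of $t_0\sqrt n$ and the first time at which $|X_s|>\Lambda\sqrt n$.

\textit{Step 1: Local equilibrium.} We claim that, for every local functional $\varphi$,
\begin{equation}\label{eq:replace}
\sup_{S+1\leq t\leq V}\big|\bar\varphi(X_t)-\langle\varphi\rangle\Phi(X_t)\big|=o_\P(\sqrt n),\qquad\sup_{t\leq(S+1)\wedge V}|X_t|\leq M|X_0|+o_\P(\sqrt n).
\end{equation}
Let $f=\bar\varphi-\langle\varphi\rangle\Phi$, and fix $t\in[S,t_0\sqrt n]$. The functionals $P^G_{t-s}f$ have uniformly bounded norms $\|\cdot\|$. Consider the increments of $s\mapsto P^G_{t-s}f(X_s)$ on $[t-S,t]$, stopped at $V$. Their drift is the integral of $\theta_nn^{-1/2}\Ic P^G_{t-s}f(X_s)$, which is $O(S)$. Their martingale part has bounded jumps and predictable quadratic variation $O(S\sqrt n)$. By Burkholder's inequality with exponent $20$, it exceeds $n^{2/5}$ in absolute value with probability $O(n^{-2})$.

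A union bound shows that, with high probability,
\[
|f(X_t)-P^G_Sf(X_{t-S})|\leq2n^{2/5}\qquad\text{for all }t\in n^{-1}\mathbb Z\cap[S,V].
\]
By \eqref{eq:loceq}, $P^G_Sf(X_{t-S})=o(\sqrt n)$ at these times. The total jump rate of $X$ is $O(n)$. So, with high probability, there are at most $n^{2/5}$ jumps between any two consecutive grid points up to time $t_0\sqrt n$. This proves the first part of \eqref{eq:replace}. The second follows from the same argument, applied to $f=|\cdot|$ on the interval $[0,t]$, because $F_t(X_0)\leq M|X_0|$.

\textit{Step 2: Localisation.} Fix $z_0,\Lambda_0>0$. Let $V'$ be the minimum of $t_0\sqrt n$ and the first time at which $\Phi(X_s)\geq z_0\sqrt n$. Choose $\Lambda=z_0+M\Lambda_0+1$. On the event $\{Z^n_0\leq\Lambda_0,\ V<V'\}$ we have $|X_V|>\Lambda\sqrt n$. On the same event, \eqref{eq:replace} with $\bar\varphi=|\cdot|$ gives $|X_V|\leq(\Lambda-1)\sqrt n+o_\P(\sqrt n)$. So this event has probability tending to $0$. Since $(Z^n_0)$ is tight, convergence in probability up to time $V$, for every $\Lambda$, implies the same convergence up to time $V'$.

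\textit{Step 3: Characteristics.} The jumps of $Y^n$ are at most $M/\sqrt n$. Its drift and its predictable quadratic variation have respective densities
\[
\Big(\Lc\Phi+\frac{\theta_n}{\sqrt n}\Ic\Phi\Big)(X_{t\sqrt n})\qquad\text{and}\qquad\frac{1+O(n^{-1/2})}{\sqrt n}\,\Qc\Phi(X_{t\sqrt n}).
\]
Suppose that $S+1\leq t\sqrt n<V$. By \eqref{eq:drift}, \eqref{eq:grad}, \eqref{eq:replace} and \eqref{eq:const}, these densities equal
\[
\beta\theta Y^n_t-\frac{\sigma^2}{2}(Y^n_t)^2+O\big(e(X_{t\sqrt n})\big)\qquad\text{and}\qquad m\sigma^2Y^n_t,
\]
up to errors that are uniformly bounded by $C\Lambda e^{-cR}+o_\P(1)$, where $R$ is arbitrary. For $t\sqrt n<(S+1)\wedge V$, they are $O(1+e(X_{t\sqrt n}))$, and the length of this interval of values of $t$ tends to $0$. Finally, Lemma~\ref{lem:surv} gives
\[
\E\int_0^{t_0}e(X_{t\sqrt n})\,dt\leq\frac{n^{1/3}}{\sqrt n}\int_0^{t_0\sqrt n}\frac{C\,ds}{1+s}\to0 .
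\]
Hence the two integrated characteristics differ from those of \eqref{eq:SDE}, evaluated along $Y^n$, by $o_\P(1)$, uniformly for $t\sqrt n\leq V'$.

Extend the coefficients of \eqref{eq:SDE} by $0$ on $(-\infty,0)$. They are continuous, and the martingale problem is well posed. The diffusion approximation theorem \cite[Theorem 7.4.1]{EK} requires exactly what we have checked: vanishing jumps, and convergence in probability of the two characteristics up to the exit time of each bounded interval. It gives the convergence of $Y^n$. In particular, $V'=t_0\sqrt n$ with probability close to $1$ when $z_0$ is large. The last assertion then follows from \eqref{eq:replace} with $\bar\varphi=|\cdot|$.
\end{proof}

\subsection{Proofs of Theorem~\ref{th:SL} and Theorem~\ref{th:E}}

\begin{proof}[Proof of Theorem~\ref{th:SL}]
By Lemma~\ref{lem:surv}, the variables $Z^n_\delta$ and $Y^n_\delta\leq MZ^n_\delta$ are tight for each $\delta>0$. From any subsequence, extract a further one along which $Y^n_{1/k}$ converges in law for every integer $k\geq1$. By the Markov property and Proposition~\ref{prop:diff}, $Z^n$ converges along it, locally uniformly on $(0,\infty)$, to a continuous Markov process $(Y_t)_{t>0}$ with the transition kernel of \eqref{eq:SDE}. It remains to identify the law of $Y_t$ for each $t$.

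By monotonicity in the starting point, $Y_t$ is stochastically smaller than $Z^\infty_{t-\delta}$ for all $\delta\in(0,t)$. Letting $\delta\to0$ shows that it is stochastically smaller than $Z^\infty_t$.

Conversely, fix $z>0$, and let $\eta$ be a uniform subset of $G$ of size $k=\lceil2z\sqrt n\rceil$. By Lemma~\ref{lem:two}(ii),
\[
F_t(\eta)\geq\sum_{x\in\eta}F_t(\{x\})-\sum_{x\neq y\in\eta}\Gamma^G_t(x,y).
\]
Lemma~\ref{lem:compare} and the bound on the row sums of $\Gamma^G_t$ give $\E[\Phi(\eta)]\geq(m-o(1))k-CSk^2/n\geq z\sqrt n$ for large $n$. Choose a realisation with $\Phi(\eta)\geq z\sqrt n$ and remove its points one at a time. As $\|\Phi\|\leq M$, we find sets $\eta_n$ with $|\eta_n|=O(\sqrt n)$ and $\Phi(\eta_n)/\sqrt n\to z$. The process started from all vertices contains the one started from $\eta_n$. By Proposition~\ref{prop:diff}, $Y_t$ is therefore stochastically larger than $Z^z_t$. Letting $z\to\infty$ completes the proof.
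\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:E}]
By Theorem~\ref{th:SL}, $\liminf_n\P(\tau_n>t\sqrt n)\geq\P(Z^\infty_t>0)=\P(\zeta>t)$. For $\delta\in(0,1)$ and $z>0$, the Markov property and Lemma~\ref{lem:surv} give
\[
\limsup_n\P\big(\tau_n>(t+\delta)\sqrt n\big)\leq\P(Z^\infty_t\geq z)+Cz/\delta\leq\P(\zeta>t)+Cz/\delta .
\]
Letting $z\to0$ and then $\delta\to0$ proves convergence in law. By monotonicity and the Markov property, $\P(\tau_n>kt\sqrt n)\leq\P(\tau_n>t\sqrt n)^k$ for all integers $k\geq1$. The tails are thus uniformly exponential, and all moments converge.

For $\theta=0$, the scale function of \eqref{eq:SDE} has derivative $e^{z^2/(2m)}$. The Green's function formula for a diffusion started from an entrance boundary yields
\[
\E[\zeta]=\int_0^\infty\frac{2}{m\sigma^2z}\int_0^ze^{(y^2-z^2)/(2m)}dy\,dz=\frac{2}{m\sigma^2}\int_0^1\sqrt{\frac{\pi m}{2(1-w^2)}}\,dw=\frac{\pi^{3/2}}{\sigma^2\sqrt{2m}},
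\]
where we substituted $y=wz$.
\end{proof}

\section{Kolmogorov estimate and Yaglom law (Proofs of Theorems~\ref{th:K} and~\ref{th:Y})}\label{sec:K}

We return to $\T$ and put $\kappa=\sigma^2/2$. For $p\in(0,1]$, consider the critical process started from the product measure with density $p$. By duality, its hitting functional at time $t$ is
\[
\rho_p(t,B)=\E\big[1-(1-p)^{|\xi^B_t|}\big].
\]
We write $\rho_p(t)=\rho_p(t,\{o\})$, so that $\rho_1=\rho$. By Lemma~\ref{lem:two}(iv) and \eqref{eq:Gamma}, the state of this process at time $t$ is $(C,1/2)$-mixing, uniformly in $t$ and $p$.

\begin{lemma}\label{lem:ode}
Fix $x_0>0$. Suppose that $\rho_p\leq a$ on $[t_0,\infty)$, and let $t_1=t_0+S$, with $S$ as in \eqref{eq:scales}. As $a\to0$, uniformly in $p$, $t_0$ and $s\in[0,x_0/a]$,
\[
\rho_p(t_1+s)=\Big(\frac1{\rho_p(t_1)}+\kappa s\Big)^{-1}+o(a).
\]
\end{lemma}

\begin{proof}
For $t\geq t_1$, apply Proposition~\ref{prop:ric} to the state at time $t-S$. Since $\alpha=\rho_p(t)+o(a)$, we get
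\[
\rho_p(t+s)=\rho_p(t)-\kappa\rho_p(t)^2s+o(a^2S),\qquad s\in[0,S].
\]
So the function $w(x)=\rho_p(t_1+x/a)/a$, which takes values in $[0,1]$, follows the Euler scheme for $w'=-\kappa w^2$, with step $aS\to0$ and error $o(aS)$ per step. Summing over the steps gives $w(x)=w(0)-\kappa\int_0^xw^2+o(1)$ on $[0,x_0]$. Gronwall's lemma then gives $w(x)=w(0)/(1+\kappa xw(0))+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:K}]
\textit{Step 1: Upper bound.} By \eqref{eq:MSZ}, $t(a)=\inf\{t:\rho(t)\leq a\}$ is finite. Apply Lemma~\ref{lem:ode} with $p=1$, $t_0=t(a)$ and $s=2/(\kappa a)$. It shows that $\rho(t_1+s)\leq a/3+o(a)$, so that $t(a/2)\leq t(a)+3/(\kappa a)$ for small $a$. Summing over dyadic values gives $t(a)\leq C/a$, that is, $\rho(t)\leq C_4/t$.

\textit{Step 2: The constant.} Fix $\delta\in(0,1)$, and apply Lemma~\ref{lem:ode} with $p=1$, $t_0=\delta t$ and $a=C_4/(\delta t)$. As $t\to\infty$, we have $t_1\sim\delta t$ and
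\[
\rho(t)=\Big(\frac1{\rho(t_1)}+\kappa(t-t_1)\Big)^{-1}+o(1/t).
\]
By \eqref{eq:mom}, $0\leq1/\rho(t_1)\leq C(1+t_1)$. Hence all limit points of $t\rho(t)$ lie between $1/(\kappa+C\delta)$ and $1/(\kappa(1-\delta))$. Letting $\delta\to0$ gives $t\rho(t)\to1/\kappa$.

\textit{Step 3: General initial sets.} Take $a=1/t$. For every $p$, we have $\rho_p(t-S)\leq\rho(t-S)\leq Ca$. Applying \eqref{eq:ric1} to the state at time $t-S$, with $B=A$ and $B=\{o\}$, we obtain, uniformly in $p$,
\begin{equation}\label{eq:genA}
\rho_p(t,A)=h(A)\rho_p(t)+o(1/t).
\end{equation}
The case $p=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Y}]
Fix $y>0$ and let $p=1-e^{-y/t}$. We have $\rho_p\leq Mp$ at all times, so Lemma~\ref{lem:ode} applies with $a=Mp$ and $t_0=0$. By \eqref{eq:mom} and Proposition~\ref{prop:h},
\[
\rho_p(S)=p\,\E|\xi_S|+O(p^2S)\sim my/t .
\]
Therefore $t\rho_p(t)\to my/(1+\kappa my)$. Combining this with \eqref{eq:genA} and Theorem~\ref{th:K}, we find
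\[
\E\Big[e^{-y|\xi^A_t|/t}\,\Big|\,\xi^A_t\neq\emptyset\Big]=1-\frac{\rho_p(t,A)}{\rho_1(t,A)}\to\frac{1}{1+\kappa my}.
\]
This is the Laplace transform of the exponential law with mean $\kappa m=m\sigma^2/2$.
\end{proof}

\appendix

\section{Appendix: Non-backtracking walks}\label{sec:app}

\begin{lemma}\label{lem:nb}
Assume (G1). There are $C,c>0$, depending only on $d$ and $\varepsilon$, such that for all $r\geq1$ and all functions $f,g$ of a directed edge,
\[
\big|\Cov\big(f(W_0,W_1),g(W_{r-1},W_r)\big)\big|\leq Ce^{-cr}\|f\|_2\|g\|_2 ,
\]
where the norms refer to the uniform probability measure on directed edges.
\end{lemma}

\begin{proof}
The directed edges visited by $W$ form a stationary Markov chain, whose transition matrix is the non-backtracking matrix divided by $d-1$. By \cite[Proposition 3.1]{LP}, the restriction of the non-backtracking matrix to functions of mean zero is unitarily equivalent to a block-diagonal matrix. Each block is either the number $\pm1$ or an upper triangular $2\times2$ matrix. In the latter case, the off-diagonal entry has modulus at most $2(d-1)$, and the diagonal entries are the roots of $z^2-\mu z+d-1$ for a non-trivial eigenvalue $\mu$ of the adjacency matrix. As $|\mu|\leq d-\varepsilon$ and $d\geq3$, all diagonal entries have modulus at most $(1-c)(d-1)$. Taking powers of the blocks gives the claim.
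\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rrg}]
By Friedman's theorem~\cite{Fri}, with high probability all eigenvalues except $d$ have modulus at most $2\sqrt{d-1}+o(1)$. This gives (G1). Under (G1), Lemma~\ref{lem:nb}, applied to the indicator function of each vertex, shows that $\P(W_r=W_0)\leq1/n+Ce^{-cr}$. So (G2) holds for $r>C_5\log n$, if $C_5$ is large.

For $r\leq C_5\log n$, we use the configuration model and reveal the pairing along the walk. The averaged probability that the walk visits some vertex twice in its first $r$ steps is at most $Cr^2/n$. The probability that the configuration model is simple is bounded away from $0$, so the same bound holds for the uniform regular graph. Hence $\sum_{1\leq r\leq C_5\log n}\P(W_r=W_0\mid G_n)$ has expectation $O((\log n)^3/n)$, and Markov's inequality gives (G2) with high probability.
\end{proof}

\begin{thebibliography}{99}

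\bibitem{BW} D.~J. Barsky and C.~C. Wu. Critical exponents for the contact process under the triangle condition. {\em J. Stat. Phys.}, 91:95--124, 1998.

\bibitem{BK} J.~van den Berg and H.~Kesten. Asymptotic density in a coalescing random walk model. {\em Ann. Probab.}, 28:303--352, 2000.

\bibitem{BT} F.~Boenkost and J.~Tourniaire. Power-law scaling of the effective population size in a branching particle system for moderate mutation-selection. arXiv:2404.17527, 2024.

\bibitem{DL} R.~G. Dolgoarshinnykh and S.~P. Lalley. Critical scaling for the SIS stochastic epidemic. {\em J. Appl. Probab.}, 43:892--898, 2006.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. {\em Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fer} J.~Fernley. The second phase transition of the contact process on a random regular graph. {\em Electron. J. Probab.}, 31, Paper No.~103, 2026.

\bibitem{Fox} E.~Foxall. Extinction time of the logistic process. {\em J. Appl. Probab.}, 58:637--676, 2021.

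\bibitem{Fri} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\em Mem. Amer. Math. Soc.}, 195(910), 2008.

\bibitem{HH} R.~van der Hofstad and M.~Holmes. The survival probability and $r$-point functions in high dimensions. {\em Ann. of Math.}, 178:665--685, 2013.

\bibitem{HS} R.~van der Hofstad and A.~Sakai. Convergence of the critical finite-range contact process to super-Brownian motion above the upper critical dimension: the higher-point functions. {\em Electron. J. Probab.}, 15:801--894, 2010.

\bibitem{LS} S.~Lalley and W.~Su. Contact processes on random regular graphs. {\em Ann. Appl. Probab.}, 27:2061--2097, 2017.

\bibitem{Lam} A.~Lambert. The branching process with logistic growth. {\em Ann. Appl. Probab.}, 15:1506--1535, 2005.

\bibitem{Lig96} T.~M. Liggett. Multiple transition points for the contact process on the binary tree. {\em Ann. Probab.}, 24:1675--1710, 1996.

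\bibitem{Lig99} T.~M. Liggett. {\em Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.

\bibitem{LP} E.~Lubetzky and Y.~Peres. Cutoff on all Ramanujan graphs. {\em Geom. Funct. Anal.}, 26:1190--1216, 2016.

\bibitem{MSZ} G.~J. Morrow, R.~B. Schinazi, and Y.~Zhang. The critical contact process on a homogeneous tree. {\em J. Appl. Probab.}, 31:250--255, 1994.

\bibitem{MV} J.-C. Mourrat and D.~Valesin. Phase transition of the contact process on random regular graphs. {\em Electron. J. Probab.}, 21, Paper No.~31, 2016.

\bibitem{NP} A.~Nachmias and Y.~Peres. Critical percolation on random regular graphs. {\em Random Structures Algorithms}, 36:111--148, 2010.

\bibitem{Pem} R.~Pemantle. The contact process on trees. {\em Ann. Probab.}, 20:2089--2116, 1992.

\bibitem{Pow} E.~Powell. An invariance principle for branching diffusions in bounded domains. {\em Probab. Theory Relat. Fields}, 173:999--1062, 2019.

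\bibitem{Sch} R.~H. Schonmann. The triangle condition for contact processes on homogeneous trees. {\em J. Stat. Phys.}, 90:1429--1440, 1998.

\bibitem{Sta} A.~M. Stacey. The existence of an intermediate phase for the contact process on trees. {\em Ann. Probab.}, 24:1711--1726, 1996.

\bibitem{SS} A.~Sturm and J.~M. Swart. Subcritical contact processes seen from a typical infected site. {\em Electron. J. Probab.}, 19, Paper No.~53, 2014.

\bibitem{Sw} J.~M. Swart. The contact process seen from a typical infected site. {\em J. Theoret. Probab.}, 22:711--740, 2009.

\bibitem{Wu} C.~C. Wu. The contact process on a tree: behavior near the first phase transition. {\em Stochastic Process. Appl.}, 57:99--112, 1995.

\end{thebibliography}
\end{document}
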